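# Exact Order of the Pickands Constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** In statistics and applied probability, tail approximations for the maximum of a Gaussian process depend on the Pickands constant $H_\alpha$, where $\alpha\in(0,2]$ measures the smoothness of the process. The constant is known only for $\alpha=1$ and $\alpha=2$. For rough processes, the existing upper and lower bounds differ by a factor that is exponential in $1/\alpha$. We close this gap by showing that, up to universal constant factors,
$$H_\alpha\asymp \alpha^{-2/3}\,(e^3\alpha/2)^{1/\alpha}\exp\big(-2^{1/3}a\,\alpha^{-1/3}\big),$$
where $-a=-2.338\ldots$ is the largest zero of the Airy function. The proof reduces both bounds to differential inequalities for a single one-dimensional diffusion. We also obtain the leading correction to $H_\alpha$ as $\alpha\uparrow2$, which shows that the conjectured formula $H_\alpha=1/\Gamma(1/\alpha)$ fails at the smooth end of the range as well.

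## 1 Introduction

Many statistical procedures are calibrated by the probability that a Gaussian process crosses a high level. Examples include simultaneous confidence bands (Bickel and Rosenblatt, 1973) and scan statistics. Let $X$ be a centered stationary Gaussian process with continuous paths, whose covariance satisfies $r(t)=1-|t|^\alpha+o(|t|^\alpha)$ as $t\to0$ and $r(t)<1$ for $t\ne0$. The theorem of Pickands (1969), see also Piterbarg (1996), states that
$$\Pr\Big\{\sup_{0\le t\le L}X(t)>u\Big\}\sim H_\alpha\,L\,u^{2/\alpha}\{1-\Phi(u)\}\qquad(u\to\infty),\tag{1}$$
where $\Phi$ is the standard normal distribution function.

Everything in (1) is explicit except $H_\alpha$. The known values $H_1=1$ and $H_2=\pi^{-1/2}$ led to the conjecture $H_\alpha=1/\Gamma(1/\alpha)$. This formula agrees with the first-order expansion at $\alpha=1$ (Delorme et al., 2017), but not with the simulations of Dieker and Yakir (2014).

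The size of $H_\alpha$ is least understood when $\alpha$ is small. The bounds of Shao (1996) imply that all limit points of $H_\alpha^\alpha/\alpha$ as $\alpha\to0$ lie between $1/4$ and $52$. The lower value was raised to $e/4$ by Dębicki et al. (2003) and to $e/2$ by Harper (2013). Harper (2017) raised it to $1.1527e\approx3.13$, which refuted the conjecture for small $\alpha$. To our knowledge, the correct exponential rate has remained open, and the limit was not known to exist.

We show that the limit is $e^3/2\approx10.04$. We also identify the subexponential and polynomial factors, so that $H_\alpha$ is determined up to universal constants. In brief, we decompose fractional Brownian motion by scale and follow one diffusion at each location. A supersolution of a linear equation for this diffusion bounds $H_\alpha$ from above. A subsolution of the corresponding Fisher–KPP equation bounds it from below.

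Several ingredients come from earlier work. Very rough fractional Brownian motion is known to resemble a log-correlated field (Fyodorov et al., 2016). Comparison with trees and decomposition by scale are standard for such fields (Kahane, 1985; Bacry and Muzy, 2003; Bramson and Zeitouni, 2012), and weighted second moments are standard on trees (Lyons, 1992). Our tree is a discounted branching random walk (Athreya, 1985). Fang and Zeitouni (2012) found a cube-root slowdown for branching Brownian motion with decreasing variance, and its Airy coefficient appears in Mallein (2015), Nolen et al. (2015), and Maillard and Zeitouni (2016). Those results concern the typical maximum over a finite time horizon. In contrast, $H_\alpha$ describes the far tail of a field that has infinitely many scales and no tree structure. We therefore prove the required estimates directly.

## 2 Preliminary

Let $B_\alpha$ be a continuous centered Gaussian process with $B_\alpha(0)=0$ and $\operatorname{Var}\{B_\alpha(t)-B_\alpha(s)\}=|t-s|^\alpha$. For a centered Gaussian family $X=(X_i)$, define
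$$\mathcal E(X)=\mathrm E\sup_i\exp\{X_i-\operatorname{Var}(X_i)/2\}.$$
Let $H_\alpha(L)$ be the value of $\mathcal E$ for $\sqrt2B_\alpha$ on $[0,L]$. The Pickands constant is $H_\alpha=\lim_{L\to\infty}H_\alpha(L)/L$. By continuity, suprema over intervals may be restricted to countable dense sets.

We use three known facts. The first is a form of the Slepian–Kahane inequality (Kahane, 1985), and the third uses the change of measure of Dieker and Yakir (2014). Appendix A.1 gives the proofs for completeness.

**Lemma 2.1.**

(i) *If two centered Gaussian families on a countable set satisfy $\operatorname{Var}(X_i-X_j)\le\operatorname{Var}(X_i'-X_j')$ for all $i,j$, then $\mathcal E(X)\le\mathcal E(X')$.*

(ii) *$H_\alpha\le H_\alpha(L)/L$ for every $L>0$.*

(iii) *Let $X$ be a centered Gaussian process with stationary increments, $X(0)=0$, and $\operatorname{Var}X(t)=2v(t)\le2|t|^\alpha$. For every $\delta>0$,*
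$$H_\alpha\ge\delta^{-1}\Pr\{X(j\delta)<v(j\delta)\text{ for all integers }j\neq0\}.$$

The Airy function satisfies $\mathrm{Ai}''(t)=t\,\mathrm{Ai}(t)$. It is positive on $(-a,\infty)$, with $\mathrm{Ai}(-a)=0$ and $\mathrm{Ai}'(-a)>0$. Both $\mathrm{Ai}$ and $\mathrm{Ai}'$ decay faster than exponentially at $+\infty$ (Olver et al., 2010, Chapter 9).

Throughout, $c$ and $C$ are positive universal constants that may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. We write
$$\rho=\frac\alpha2,\qquad \nu=\frac2\alpha-1,\qquad k=(\sqrt2\,\alpha)^{1/3},\qquad x_*=\frac ak,$$
$$\Theta_\alpha=\alpha^{-2/3}(e^3\alpha/2)^{1/\alpha}e^{-\sqrt2x_*}.$$
Note that $\sqrt2x_*=2^{1/3}a\,\alpha^{-1/3}$.

## 3 Methodology

### 3.1 Decomposition by Scale

We compare $\sqrt2B_\alpha$ with fields whose value at each location has the form $\sqrt2\int e^{-\rho s}dW_s$. Here $W$ is a standard Brownian motion, and time $s$ corresponds to spatial scale $e^{-s}$. To each such $W$ we attach the diffusion
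$$\xi_s=e^{\rho s}\Big\{x+\int_0^se^{-\rho u}(dW_u-\sqrt2\,du)\Big\},\qquad d\xi_s=(\rho\xi_s-\sqrt2)\,ds+dW_s.\tag{2}$$
If the field exceeds $4/\alpha-\sqrt2x$ at that location, then $\xi_s\to+\infty$. The field has variance $1/\rho$, so in standard units this level is
$$y(x)=2/\sqrt\rho-\sqrt{2\rho}\,x.$$

The generator of (2) is $\mathcal Af=f''/2+(\rho x-\sqrt2)f'$. The number of distinguishable locations grows like $e^s$, so the relevant operator is $\mathcal A+1$. With $G(x)=\sqrt2x-\rho x^2/2=1/\rho-y(x)^2/4$, differentiation gives
$$(\mathcal A+1)(e^Gw)=e^G\big(w''/2+qw\big),\qquad q(x)=\sqrt2\rho x-\rho^2x^2/2-\rho/2.\tag{3}$$
If only the linear term of $q$ is retained, the equation $w''/2+qw=0$ is solved by $\mathrm{Ai}(-kx)$, whose first zero is $x_*$.

### 3.2 Construction of the Upper and Lower Bounds

The following lemmas turn differential inequalities into bounds on $H_\alpha$.

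**Lemma 3.1.** *Let $f$ be positive and $C^2$ on $(-\infty,b]$, with $(\mathcal A+1)f\le0$. Then*
$$H_\alpha\le(e^3\alpha/2)^{1/\alpha}\Big\{e^{-\sqrt2b}+\frac{2\sqrt2}{f(b)}\int_{-\infty}^be^{-\sqrt2x}f(x)\,dx\Big\}.$$

**Lemma 3.2.** *Let $\alpha\le1/2$, and let $\varphi$ be $C^2$ on $(-\infty,b]$ with $\varphi(b)=0$. Suppose that $0<\varphi\le1$ and $(\mathcal A+1)\varphi\ge\varphi^2$ on $(-\infty,b)$, and that for some $\kappa>0$,*
$$\varphi(x)\sim\kappa\,y(x)^\nu e^{-y(x)^2/2}\qquad(x\to-\infty).$$
*Then $H_\alpha\ge\kappa/40$.*

Lemma 3.1 follows from a comparison with a dyadic tree. That comparison cannot be reversed, because nearby points may lie on distant branches. Lemma 3.2 therefore uses a translation-invariant field, in which two locations become independent below the scale of their distance.

## 4 Theoretical Properties

We first study the solution of $(\mathcal A+1)\varphi_0=0$ that satisfies $\varphi_0(x)\sim y(x)^\nu e^{-y(x)^2/2}$ as $x\to-\infty$. It is constructed in Appendix A.2.

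**Lemma 4.1.** *For all sufficiently small $\alpha$, the function $\varphi_0$ has a smallest zero $z$. Moreover:*

(i) *$0<z\le x_*+1$;*

(ii) *$0<|\varphi_0'(z)|\le C/\Theta_\alpha$;*

(iii) *$\varphi_0'(x)\ge1.2\,\varphi_0(x)$ for $x\le z-10$.*

Lemma 4.1 allows us to turn a small multiple of $\varphi_0/|\varphi_0'(z)|$ into a subsolution for Lemma 3.2. The resulting lower bound matches the upper bound that the Airy function gives in Lemma 3.1.

**Theorem 4.2.** *There are universal constants $0<c<C<\infty$ such that, for all $\alpha\in(0,2]$,*
$$c\ \le\ \frac{H_\alpha}{\alpha^{-2/3}\,(e^3\alpha/2)^{1/\alpha}\exp(-2^{1/3}a\,\alpha^{-1/3})}\ \le\ C.$$
*In particular, $H_\alpha^\alpha/\alpha\to e^3/2$ as $\alpha\to0$.*

Theorem 4.2 identifies every unbounded term of $\log H_\alpha$:
$$\log H_\alpha=\frac{\log\alpha+3-\log2}{\alpha}-\frac{2^{1/3}a}{\alpha^{1/3}}+\frac23\log\frac1\alpha+O(1).$$

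Near $\alpha=2$, a bound up to constants is uninformative, so we establish a finer expansion there.

**Theorem 4.3.** *As $\varepsilon\downarrow0$,*
$$H_{2-\varepsilon}=\frac1{\sqrt\pi}\Big\{1+\frac\varepsilon4\log\frac1\varepsilon+O\Big(\varepsilon\sqrt{\log(1/\varepsilon)}\Big)\Big\}.$$

Thus the left derivative of $H_\alpha$ at $\alpha=2$ is $-\infty$.

## 5 Application

Suppose that a level-crossing test is calibrated by (1), with $1/\Gamma(1/\alpha)$ in place of $H_\alpha$. For fixed $\alpha$, the ratio of its true size to its nominal size tends to $H_\alpha\Gamma(1/\alpha)$ as the threshold grows. Theorem 4.2 and Stirling's formula give
$$H_\alpha\Gamma(1/\alpha)\asymp\alpha^{-1/6}(e^2/2)^{1/\alpha}\exp(-2^{1/3}a\,\alpha^{-1/3}).$$
The sharp base is therefore $e^2/2\approx3.69$, compared with the lower bound $1.1527$ of Harper (2017).

The function $1/\Gamma(1/\alpha)$ is smooth at $\alpha=2$, so Theorem 4.3 gives $H_\alpha\Gamma(1/\alpha)>1$ for all $\alpha<2$ sufficiently close to $2$. The conjectured formula thus understates the crossing probability at both ends of the range.

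## 6 Concluding Remarks

We have determined the Pickands constant up to universal factors and found its leading correction at $\alpha=2$. Two questions are not answered here. First, we do not show that $H_\alpha/\Theta_\alpha$ converges as $\alpha\to0$. Second, we obtain $H_\alpha>1/\Gamma(1/\alpha)$ only near the two ends of the range. Whether it holds for every $\alpha\notin\{1,2\}$ is left open.

---

# Appendix

## A Details of the Main Paper

### A.1 Details of Lemma 2.1

For (i), monotone convergence reduces the claim to a finite index set. Take $X$ and $X'$ independent, and let $\Delta=\operatorname{Cov}(X')-\operatorname{Cov}(X)$. Let $Y_i(s)$ be $\sqrt{1-s}X_i+\sqrt sX_i'$ minus half its variance.

For $p\ge1$, put $F(y)=(\sum_ie^{py_i})^{1/p}$. Then $\sum_j\partial_{ij}F=\partial_iF$, and $\partial_{ij}F\le0$ for $i\ne j$. Gaussian integration by parts gives
$$\frac d{ds}\mathrm EF\{Y(s)\}=\frac12\sum_{i,j}\Delta_{ij}\mathrm E\partial_{ij}F-\frac12\sum_i\Delta_{ii}\mathrm E\partial_iF=-\frac14\sum_{i\neq j}(\Delta_{ii}+\Delta_{jj}-2\Delta_{ij})\mathrm E\partial_{ij}F\ge0.$$
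Letting $p\to\infty$ proves (i).

By (i), $\mathcal E$ depends only on the variances of increments. Hence $H_\alpha(nL)\le nH_\alpha(L)$, which proves (ii).

For (iii), put $V_j=X(j\delta)-v(j\delta)$. Under the probability measure with density $e^{V_j}$, the family $(V_i-V_j)_i$ has the original law of $(V_{i-j})_i$. Therefore
$$H_\alpha(n\delta)\ge\sum_{j=1}^n\mathrm E\big[e^{V_j};\,V_i<V_j\text{ for all integers }i\ne j\big]=n\Pr(V_i<0\text{ for all }i\ne0).$$
Divide by $n\delta$ and let $n\to\infty$. ∎

### A.2 Details of the Function $\varphi_0$

For $\sigma>0$, define the parabolic cylinder integral
$$\Psi(y)=\frac1{\sqrt{2\pi}}\int_{\mathbb R}\zeta^\nu e^{\zeta^2/2-y\zeta}\,dt,\qquad \zeta=\sigma+it.$$
It is real, and it does not depend on $\sigma$ by Cauchy's theorem. Integrating the derivative of $\zeta^{\nu+1}e^{\zeta^2/2-y\zeta}$ gives $\Psi''+y\Psi'+(\nu+1)\Psi=0$.

In the variable $y$ we have $\mathcal A=\rho(\partial_y^2+y\partial_y)$, and $\nu+1=1/\rho$. Hence $\varphi_0(x)=\Psi\{y(x)\}$ solves $(\mathcal A+1)\varphi_0=0$.

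Taking $\sigma=y>0$ gives $\Psi(y)=e^{-y^2/2}\mathrm E(y+iN)^\nu$, where $N$ is standard normal. By dominated convergence, $\Psi(y)\sim y^\nu e^{-y^2/2}$ as $y\to\infty$.

Since $|\zeta|^\nu\le\sigma^\nu\exp\{\nu t^2/(2\sigma^2)\}$, we also have, for $\sigma^2>\nu$,
$$|\Psi(y)|\le\sigma^\nu e^{\sigma^2/2-\sigma y}(1-\nu/\sigma^2)^{-1/2}.$$
Let $\alpha\le1$, and take $\sigma=(1+d)/\sqrt\rho$ with $d=\alpha^{1/3}$. Then $(1-\nu/\sigma^2)^{-1/2}\le C\alpha^{-1/6}$ and $\sigma^\nu\le\sqrt\rho\,(2/\alpha)^{1/\alpha}(1+d)^{1/\rho}$. In addition,
$$\frac{\log(1+d)}\rho+\frac{\sigma^2}2-\sigma y(x)=-\frac3\alpha+\frac{\log(1+d)-d+d^2/2}{\rho}+\sqrt2(1+d)x.$$
The middle term on the right is at most $d^3/(3\rho)=2/3$. Moreover, $d\cdot x\le C$ for $x\le x_*+1$. Consequently,
$$|\varphi_0(x)|\le C\alpha^{1/3}(e^3\alpha/2)^{-1/\alpha}e^{\sqrt2x}\qquad(x\le x_*+1).\tag{4}$$

## B Proof

### B.1 Proof of Lemma 3.1

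Let $h=\log2$ and $T=(2/\alpha)^{1/\alpha}$. Attach an independent Brownian path of duration $h$ to each edge of the infinite binary tree. Let $\omega=(\omega_0,\omega_1,\ldots)$ range over the binary sequences that are eventually zero. Concatenating the paths along $\omega$ gives a Brownian motion $W^\omega$. Define
$$X(\omega)=\sqrt2\int_0^\infty e^{-\rho s}dW^\omega_s,\qquad t(\omega)=T\sum_{n\ge0}\omega_n2^{-n-1}.$$
If $\omega$ and $\omega'$ first differ at digit $n$, their Brownian motions agree until time $nh$ and have independent increments afterwards. Thus
$$\operatorname{Var}\{X(\omega)-X(\omega')\}=\frac4\alpha2^{-\alpha n}=2(T2^{-n})^\alpha\ge2|t(\omega)-t(\omega')|^\alpha.$$
Put $\Lambda=4/\alpha-\sup_\omega X(\omega)$. Since $\operatorname{Var}X(\omega)=2/\alpha$, Lemma 2.1 gives
$$H_\alpha\le T^{-1}\mathcal E(X)=(e^3\alpha/2)^{1/\alpha}\int_{\mathbb R}\sqrt2e^{-\sqrt2x}\Pr(\Lambda<\sqrt2x)\,dx.\tag{5}$$

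Fix $x<b$, and run (2) along every ray. If $\Lambda<\sqrt2x$, the diffusion tends to $+\infty$ on some ray and therefore hits $b$.

Let $\tau$ be the hitting time of $b$ for a single diffusion. The process $e^{s\wedge\tau}f(\xi_{s\wedge\tau})$ is a nonnegative local supermartingale, so $\mathrm E[e^\tau;\tau<\infty]\le f(x)/f(b)$. There are $2^{n+1}$ edges in the time interval $(nh,(n+1)h]$. A union bound over edges gives
$$\Pr(\Lambda<\sqrt2x)\le\sum_{n\ge0}2^{n+1}\Pr\{nh<\tau\le(n+1)h\}\le2f(x)/f(b).$$
Use this in (5) for $x<b$, and bound the probability by one for $x\ge b$. ∎

### B.2 Proof of Lemma 3.2

**Step 1: the comparison field.** Let $J\ge2$ be an integer and $S=\log J$. The kernel $(1-|t|)_+$ is positive definite. Hence there is a $J$-dimensional Gaussian process with independent increments whose coordinates are standard Brownian motions satisfying
$$d\langle W^i,W^j\rangle_s=(1-e^s|i-j|/J)_+\,ds.$$
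Put $Y_j=\sqrt\alpha\int_0^Se^{-\rho s}dW^j_s$. Then $\operatorname{Var}Y_j\le1$. With $r=|i-j|/J$,
$$\operatorname{Var}(Y_i-Y_j)\le2\alpha\int_{\mathbb R}e^{-\alpha s}\min(e^sr,1)\,ds=\frac{2r^\alpha}{1-\alpha}.\tag{6}$$

**Step 2: a martingale at one location.** Fix $x<b$, let $\tau$ be the time at which (2) hits $b$, and put $\lambda=(\mathcal A+1)\varphi/\varphi\ge\varphi$. Define
$$Z_s=\mathbb 1(s<\tau)\,e^sD_s\,\frac{\varphi(\xi_s)}{\varphi(x)},\qquad D_s=\exp\Big\{-\int_0^s\lambda(\xi_u)\,du\Big\}.$$
By Itô's formula, $Z$ has no drift before $\tau$. It is bounded by $e^s/\varphi(x)$ and tends to zero as $s\uparrow\tau<\infty$. Hence it is a martingale with mean one.

The function $m(s)=\mathrm EZ_s^2$ is nondecreasing, and $e^{-S}m(S)\le1/\varphi(x)$. Moreover, the martingale property gives
$$\int_0^Se^{-s}m(s)\,ds=\frac1{\varphi(x)}\mathrm E\Big[Z_S\int_0^{S\wedge\tau}D_s\varphi(\xi_s)\,ds\Big]\le\frac1{\varphi(x)},\tag{7}$$
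because $D_s\varphi(\xi_s)\le D_s\lambda(\xi_s)=-D_s'$.

**Step 3: the second moment.** Let $\xi^j$ and $Z^j$ be driven by $W^j$. For $i\ne j$, put $s_{ij}=\log(J/|i-j|)\in(0,S]$. After time $s_{ij}$, the increments of $W^i$ and $W^j$ are independent of each other and of the past. Conditioning at that time and applying the Cauchy–Schwarz inequality gives
$$\mathrm E(Z^i_SZ^j_S)=\mathrm E(Z^i_{s_{ij}}Z^j_{s_{ij}})\le m(s_{ij}).$$
Let $\mu=J^{-1}\sum_jZ_S^j\mathbb 1(\xi_S^j\ge-S)$. By the monotonicity of $m$ and (7),
$$\mathrm E\mu^2\le\frac{m(S)}J+\frac2J\sum_{l=1}^{J-1}m\Big(\log\frac Jl\Big)\le3e^{-S}m(S)+2\int_0^Se^{-s}m(s)\,ds\le\frac5{\varphi(x)}.$$
The Gaussian decay of $\varphi$ implies
$$0\le1-\mathrm E\mu\le e^S\sup_{x'<-S}\varphi(x')/\varphi(x)\to0\qquad(J\to\infty).$$
Since $\Pr(\mu>0)\ge(\mathrm E\mu)^2/\mathrm E\mu^2$, we obtain $\liminf_J\Pr(\mu>0)\ge\varphi(x)/5$.

On $\{\mu>0\}$, equation (2) gives
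$$\max_jY_j\ge y(x)-e^{-\rho S}\big(2/\sqrt\rho+\sqrt\alpha\,S\big).$$
The subtracted term tends to zero. Applying this at points slightly smaller than $x$ and using the continuity of $\varphi$, we find
$$\liminf_{J\to\infty}\Pr\{\max_jY_j>y(x)\}\ge\varphi(x)/5\qquad(x<b).\tag{8}$$

**Step 4: passage to $H_\alpha$.** For $\theta>0$, let $L=\{\theta^2/(1-\alpha)\}^{1/\alpha}$. By (6) and Lemma 2.1(i),
$$H_\alpha(L)\ge\mathcal E(\theta Y)\ge\int_\theta^\infty\theta e^{\theta y-\theta^2/2}\Pr(\max_jY_j>y)\,dy.$$
Let $J\to\infty$ and apply Fatou's lemma. For large $\theta$, (8) and the assumed tail of $\varphi$ give
$$H_\alpha(L)\ge\frac\kappa{10}\theta^{\nu+1}\int_\theta^\infty e^{-(y-\theta)^2/2}dy\ge\frac\kappa{10}\theta^{2/\alpha}.$$
Divide by $L$ and let $\theta\to\infty$. The claim follows because $(1-\alpha)^{1/\alpha}\ge1/4$ for $\alpha\le1/2$. ∎

### B.3 Proof of Lemma 4.1

Write $\varphi_0=e^Gw$, so that $w''=-2qw$ by (3). Near $-\infty$, the function $w$ is positive and tends to zero. On $(-\infty,0]$ we have $q<0$, so $w$ is convex for as long as it is positive. It follows that $w$ is positive, nondecreasing, and convex on all of $(-\infty,0]$.

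**Part (i).** Suppose that $w>0$ on $(-\infty,x_*+1]$, and let $v(x)=\mathrm{Ai}\{-k(x-1)\}$. Then $v''=-2\sqrt2\rho(x-1)v$ and $v(x_*+1)=0$. Integrating $(wv'-w'v)'$ gives
$$w(x_*+1)\,v'(x_*+1)=\rho\int_{-\infty}^{x_*+1}(2\sqrt2-1-\rho x^2)\,wv\,dx.\tag{9}$$
The left side is negative.

For small $\alpha$, the integrand is nonnegative on $[-\rho^{-1/2},x_*+1]$, and its integral over $[-1,0]$ is at least $c\,w(-1)$. The integral over the remaining range is at least
$$-w(-1)\,\rho\int_{-\infty}^{-\rho^{-1/2}}x^2v\,dx=-o(1)\,w(-1),$$
because $k\rho^{-1/2}\asymp\alpha^{-1/6}$ and $\mathrm{Ai}$ decays exponentially. Thus the right side of (9) is positive, a contradiction. This proves (i).

**Part (ii).** The zero is simple by uniqueness for the differential equation. The interval $I=[0,x_*+1]$ has length $|I|\asymp1/k$, and on $I$ we have $\rho x^2\le C$ and $|q|\le Ck^2$. Put $M=\alpha^{1/3}(e^3\alpha/2)^{-1/\alpha}$. By (4), $|w|\le CM$ on $I$, and hence $|w''|\le Ck^2M$ there. Therefore
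$$\sup_I|w'|\le2|I|^{-1}\sup_I|w|+|I|\sup_I|w''|\le CkM.$$
Since $G(z)\le\sqrt2(x_*+1)$,
$$|\varphi_0'(z)|=e^{G(z)}|w'(z)|\le CkMe^{\sqrt2x_*}\le C/\Theta_\alpha.$$

**Part (iii).** Let $p=w'/w$, which is nonnegative on $(-\infty,0]$. On $[0,z)$ we have $q\ge-\rho/2$, so
$$p'=-2q-p^2\le\rho-p^2.$$
Take $\rho\le1/50$. If $p(x)\le-1/5$ at some $x<z$, then $p'\le-p^2/2$ from that point on. This forces $p$ to reach $-\infty$ within distance $10$, so $z\le x+10$. Hence $p\ge-1/5$ on $(-\infty,z-10]$. On that interval,
$$\varphi_0'/\varphi_0=\sqrt2-\rho x+p\ge\sqrt2-\rho(x_*+1)-1/5\ge1.2$$
for small $\alpha$. ∎

### B.4 Proof of Theorem 4.2

Sections B.4.1 and B.4.2 treat $\alpha\le\alpha_0$, where $\alpha_0$ is a sufficiently small universal constant.

#### B.4.1 Upper bound

Take $f(x)=e^{G(x)}\mathrm{Ai}(-kx)$ and $b=x_*-1$. Since $k^3=2\sqrt2\rho$, identity (3) gives
$$(\mathcal A+1)f=-(\rho^2x^2+\rho)f/2\le0.$$
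Since $\rho b^2\le C$ and $\mathrm{Ai}(-a+k)\ge ck$, we have $f(b)\ge cke^{\sqrt2b}$. Also,
$$\int_{-\infty}^be^{-\sqrt2x}f(x)\,dx\le k^{-1}\int_{-a}^\infty\mathrm{Ai}(t)\,dt\le C/k.$$
Lemma 3.1 yields
$$H_\alpha\le Ck^{-2}(e^3\alpha/2)^{1/\alpha}e^{-\sqrt2x_*}\le C\Theta_\alpha.$$

#### B.4.2 Lower bound

Write $r=x-z$, and define
$$u=\frac{\varphi_0}{|\varphi_0'(z)|},\qquad g=e^{G(x)-G(z)}\psi(r),\qquad\psi(r)=\frac{(r+11)_+^3}{2\cdot12^3}.$$
By Lemma 4.1(i), $q\to0$ and $G'\to\sqrt2$ uniformly on $|r|\le11$ as $\alpha\to0$. Hence $u\to-re^{\sqrt2r}$ in $C^1$ on that interval. By Lemma 4.1(iii), $u$ is increasing for $r\le-10$. Therefore $|u|$ and $g$ are bounded by a universal constant on $r\le1$. Since $\psi(1)=1/2$, we also have $u+g\le-1$ at $r=1$.

For $r\le1$ we have $\psi\le24\psi''$. Once $|q|\le1/96$ on $|r|\le11$, identity (3) gives
$$(\mathcal A+1)g\ge e^{G(x)-G(z)}\psi''(r)/4.$$
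The right side is at least $g/96$ for $r\le1$, and at least $c$ for $-10\le r\le1$.

Next, $(\mathcal A+1)u=0$ implies $(\mathcal A+1)u^2=(u')^2-u^2$. This is at least $0.44u^2$ for $r\le-10$, and at least $-C$ for $-10\le r\le1$.

For a small universal constant $\eta>0$, set
$$\varphi=\eta(u+g)+20\eta^2u^2.$$
On $r\le1$ we then have $|\varphi|\le2\eta(|u|+g)\le1$, and so $\varphi^2\le8\eta^2(u^2+g^2)$. For $r\le-10$,
$$(\mathcal A+1)\varphi\ge\eta g/96+8.8\,\eta^2u^2\ge\varphi^2.$$
For $-10\le r\le1$,
$$(\mathcal A+1)\varphi\ge c\eta-C\eta^2\ge\varphi^2.$$

The function $\varphi$ is positive for $r\le0$ and negative at $r=1$. Let $b\in(z,z+1)$ be its first zero. As $x\to-\infty$, we have $\varphi\sim\eta u$. Thus Lemma 3.2 applies with $\kappa=\eta/|\varphi_0'(z)|$, and Lemma 4.1(ii) gives $H_\alpha\ge c\Theta_\alpha$.

#### B.4.3 The remaining range

Let $\alpha\in[\alpha_0,2]$, so that $\Theta_\alpha\asymp1$. Lemma 2.1 gives $H_\alpha\le H_\alpha(1)\le H_{\alpha_0}(1)<\infty$.

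For the lower bound, note that
$$\Pr\{\sqrt2B_\alpha(t)\ge|t|^\alpha\}\le e^{-|t|^{\alpha_0}/4}\qquad(|t|\ge1).$$
For a large fixed $\delta$, these probabilities sum to at most $1/2$ over the nonzero multiples of $\delta$. Lemma 2.1(iii) then gives $H_\alpha\ge1/(2\delta)$. ∎

### B.5 Proof of Theorem 4.3

Let $\alpha=2-\varepsilon$ and $\ell=\log(1/\varepsilon)$. We use the spectral representation
$$|t|^\alpha=c_\alpha\int_0^\infty\frac{1-\cos\omega t}{\omega^{1+\alpha}}\,d\omega,\qquad c_\alpha=\frac2\pi\Gamma(1+\alpha)\sin\frac{\pi\alpha}2=2\varepsilon\{1+O(\varepsilon)\}.$$
Let $v(t)$ be the contribution of the frequencies $\omega\le\Omega$. Then $\sqrt2B_\alpha$ has the same increments in law as $X+X'$, where $X$ and $X'$ are independent and have the following properties:

- $X$ has stationary increments, $X(0)=0$, and $\operatorname{Var}X(t)=2v(t)$.
- $X'$ is stationary with variance $\sigma^2=c_\alpha\Omega^{-\alpha}/\alpha$.

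With $\beta=c_\alpha\Omega^\varepsilon/(2\varepsilon)=\Omega^\varepsilon\{1+O(\varepsilon)\}$, we have
$$\beta t^2(1-\Omega^2t^2/12)\le v(t)\le\beta t^2,\qquad v(t)\ge|t|^\alpha-2\sigma^2.\tag{10}$$

#### B.5.1 Upper bound

Take $\Omega=\varepsilon^{-1/2}$ and $L=\varepsilon^{-2}$. Then $\sigma\le C\varepsilon$ and $\sqrt\beta=1+\varepsilon\ell/4+O(\varepsilon)$. On $[0,L]$, independence gives $H_\alpha(L)\le\mathcal E(X)\,\mathcal E(X')$.

By (10) and Lemma 2.1(i), with $N$ standard normal,
$$\mathcal E(X)\le\mathrm E\sup_{0\le t\le L}e^{\sqrt{2\beta}\,tN-\beta t^2}=1+L\sqrt{\beta/\pi}.$$

The canonical distance of $X'$ is at most $\min(2\sigma,\sqrt2|t-s|^{\alpha/2})$. Dudley's entropy bound therefore gives $\mathrm E\sup_{[0,L]}X'\le C\varepsilon\sqrt\ell$. Gaussian concentration gives $\mathcal E(X')\le\exp(\mathrm E\sup X')$. Both inequalities are in Adler and Taylor (2007, Chapters 1–2). By Lemma 2.1(ii),
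$$H_\alpha\le\big(\sqrt{\beta/\pi}+\varepsilon^2\big)e^{C\varepsilon\sqrt\ell},$$
which is the required upper bound.

#### B.5.2 Lower bound

Take $\Omega=\varepsilon^{-1/2}/\ell$ and $\delta=\varepsilon^2$. Then $\sqrt\beta=1+\varepsilon\ell/4+O(\varepsilon\log\ell)$. Put $V=X-v$. By a union bound and (10),
$$\Pr\{V(\delta)<0,\ V(-\delta)<0\}\ge2\Phi\big(\sqrt{v(\delta)/2}\big)-1=\delta\sqrt{\beta/\pi}\,\{1+O(\varepsilon^2)\}.\tag{11}$$

We next show that $V$ is concave on a long portion of the grid, with high probability. For $|t|\le2/\varepsilon$, split the integral
$$v''(t)=c_\alpha\int_0^\Omega\cos(\omega t)\,\omega^{\varepsilon-1}d\omega$$
at $\omega_0=\min(\Omega,1/|t|)\ge\varepsilon/2$. The first part is at least $c_\alpha\omega_0^\varepsilon/(2\varepsilon)\ge1-o(1)$. The second part has absolute value at most $2c_\alpha\Omega^\varepsilon=O(\varepsilon)$, by the second mean value theorem. Hence $v''\ge1/2$ on this range.

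It follows that, for $|j\delta|\le1/\varepsilon$, the second difference $V(j\delta+\delta)-2V(j\delta)+V(j\delta-\delta)$ has mean at most $-\delta^2/2$. Its variance is at most
$$c_\alpha\delta^4\int_0^\Omega\omega^{3-\alpha}d\omega\le C\delta^4/\ell^2.$$
All of these second differences are therefore negative, except on an event of probability at most $C\varepsilon^{-3}e^{-c\ell^2}$. When they are negative and the event in (11) occurs, $V(j\delta)<0$ for every $j$ with $0<|j\delta|\le1/\varepsilon$.

For $|t|>1/\varepsilon$, (10) gives $\Pr\{V(t)\ge0\}\le e^{-v(t)/4}\le Ce^{-|t|/4}$. These probabilities sum over the grid to at most $C\delta^{-1}e^{-1/(4\varepsilon)}$.

Both exceptional probabilities are smaller than every power of $\varepsilon$. Lemma 2.1(iii) and (11) now give $H_\alpha\ge\sqrt{\beta/\pi}-O(\varepsilon^2)$. This completes the proof. ∎
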